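\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\Sp{\mathbb S^2}
\def\cS{\mathcal S}
\def\eps{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Generic singularities of spectral minimal partitions]{Generic singularities of spectral minimal partitions in dimension three via Aharonov-Bohm operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in a generic smooth domain of $\R^3$, all spectral minimal partitions obey the counting rules of Plateau's laws. The cells are separated by analytic walls, and the walls meet in threes at $120^\circ$ along $C^{1,\alpha}$ curves. The remaining interior singular points are isolated, and their tangent cones consist of four cells, six walls and four triple lines. The proof attaches to each cone an Aharonov-Bohm operator on the sphere. We control this operator when its poles collide, and we show that a cone does not occur generically if the operator has four eigenvalues below that of the cone.
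\end{abstract}

\maketitle

\section{Introduction}

Given a bounded domain $\Omega$ and $k\geq1$, a \emph{spectral minimal partition} is a family of disjoint domains $D_1,\dots,D_k\subset\Omega$ which minimizes
\[
\max_{1\le i\le k}\lambda_1(D_i),
\]
where $\lambda_1$ is the first Dirichlet eigenvalue. In the plane, the cells of such a partition are separated by a finite graph \cite{HHT1}. This graph is the nodal set of an eigenfunction of an Aharonov-Bohm operator, with a pole of circulation $1/2$ at each vertex of odd degree \cite{HH}. This fact motivated the study of the eigenvalues as functions of the poles, when a pole moves in the interior \cite{BNNT,AF}, reaches the boundary \cite{AFNN}, or collides with other poles \cite{FNOS,FNS}.

Much less is known about minimal partitions in dimension three; see \cite{HHT2} and the survey \cite{OV2}. The interface is smooth outside a closed singular set \cite{GS,CL,TT}, which is rectifiable and has locally finite length \cite{Al}. Two kinds of singular points have been described. Ognibene and Velichkov \cite{OV1} proved that, near a point of vanishing order $3/2$, three walls meet along a $C^{1,\alpha}$ curve. De Silva, Savin and Shahgholian \cite{DSS} proved that, near a point where the regular tetrahedral cone is a blow-up, the interface is a $C^{1,\alpha}$ image of that cone.

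For soap films, the analogous two singularities are the only ones, by Taylor's theorem \cite{Ta}. For spectral partitions this is false. Every homogeneous harmonic polynomial defines an admissible cone, and there are branched examples as well \cite{TW}. Four cells meet along a line in a minimal $4$-partition of a thin cylinder over a disk. In general it is not known whether the singular points of order larger than $3/2$ can accumulate.

In the present paper we show that these complications are not generic. For a residual set of smooth domains, and for all $k$, every interior singular point of every minimal partition is either a triple junction or an isolated vertex whose cone has four cells, six walls and four triple lines (Theorem \ref{t:main}). Furthermore, we identify the spectral quantity behind this result: generically, the Aharonov-Bohm operator of a tangent cone has at most three eigenvalues below that of the cone (Theorem \ref{t:index}).

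The closest genericity results that we know are Uhlenbeck's theorem on nodal sets of eigenfunctions \cite{U} and the result of \cite{LMNS} on planar segregated harmonic functions. We also mention \cite{FRS} for the obstacle problem and \cite{LW} for minimal hypersurfaces, where singular points are removed by means of slowly decaying Jacobi fields.

\section{Statement of the main results}

Let $\Sigma=\{y\in[0,\infty)^k: y_iy_j=0\text{ for }i\ne j\}$ and $\hat y_i=y_i-\sum_{j\neq i}y_j$. For an open set $O$ and $\lambda\ge0$, let $\cS_\lambda(O)$ be the class of maps $u\in H^1_{\rm loc}(O;\Sigma)$ such that
\begin{equation}\label{e:S}
-\Delta u_i\le\lambda u_i,\qquad -\Delta\hat u_i\ge\lambda\hat u_i\qquad\text{in }O,\quad i=1,\dots,k.
\end{equation}
A \emph{critical partition} of $\Omega$ is a nonzero $u\in \cS_\lambda(\Omega)\cap H^1_0(\Omega;\R^k)$, extended by zero. Its \emph{cells} are the sets $\{u_i>0\}$. Up to sets of capacity zero, every spectral minimal partition consists of the cells of a critical partition; see \cite[Theorem 3.4]{HHT1} and \cite{HHT2}.

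The \emph{order} $\gamma(u,x)$ is the number for which the mean of $|u|^2$ on $B_r(x)$ is $r^{2\gamma(u,x)+o(1)}$ as $r\to0$. The \emph{blow-up} of $u$ at $x$ is the limit, as $r\to0$, of $u(x+r\,\cdot)$ normalized in $L^2(\Sp)$. A \emph{cone} is a map $U\in\cS_0(\R^3)$, homogeneous of degree $\gamma>0$, with $\|U\|_{L^2(\Sp)}=1$. Its zero set on $\Sp$ is a finite graph, called the \emph{link}. We say that $U$ is
\begin{itemize}
\item of \emph{type I} if the link is a great circle;
\item of \emph{type Y} if the link consists of three meridians at angles of $120^\circ$;
\item of \emph{type T} if the link is connected, has four vertices, all of degree three, and six edges, and divides $\Sp$ into four regions.
\end{itemize}

Fix a smooth, bounded, connected open set $\Omega_*\subset\R^3$. Let $\mathcal D$ be the set of smooth embeddings $\Phi:\overline{\Omega_*}\to\R^3$ with the $C^\infty$ topology, and put $\Omega_\Phi=\Phi(\Omega_*)$. Since $\mathcal D$ is open in a separable Fr\'echet space, its residual subsets are dense.

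\begin{theorem}\label{t:main}
There is a residual set $\mathcal G\subset\mathcal D$ with the following property. Let $\Phi\in\mathcal G$, let $k\geq1$, and let $u$ be a critical partition of $\Omega_\Phi$, for instance a spectral minimal one. Then the blow-up of $u$ exists at every zero $x\in\Omega_\Phi$ and is of type I, Y or T. Moreover:
\begin{enumerate}[\rm (i)]
\item near a point of type I, the zero set is an analytic surface;
\item near a point of type Y, it consists of three $C^{1,\alpha}$ surfaces meeting at $120^\circ$ along a $C^{1,\alpha}$ curve;
\item the points of type T have no accumulation point in $\Omega_\Phi$;
\item every point of $\Omega_\Phi$ has a neighborhood which meets at most four cells.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
We do not prove that the cones of type T in Theorem \ref{t:main} are the regular tetrahedral cone, nor that their link is the complete graph on four vertices. We also say nothing about points of $\partial\Omega_\Phi$.
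\end{remark}

\subsection{Spectral characterization of generic cones}
Let $0\not\equiv u\in\cS_\lambda(O)$, with $O$ connected, and let $\Sing u$ be the set of its zeros of order larger than one. Near any other zero, the zero set is a smooth wall. We define a flat real line bundle $L_u$ over $O\setminus\Sing u$ by describing its sections. They are the functions $v$ on $\{u\ne0\}$, and $v$ is smooth across a wall if it becomes smooth when its sign is changed on one side. The function $|u|$ gives a section $\bar u$ with $-\Delta\bar u=\lambda\bar u$.

For a cone $U$, the restriction of $L_U$ to $\Sp$ has holonomy $-1$ around the odd vertices of the link and extends across the even ones. Its Laplacian is therefore the Aharonov-Bohm operator with a pole of circulation $1/2$ at each odd vertex. We write its eigenvalues, with multiplicity, as $\gamma_l(\gamma_l+1)$, where $0\le\gamma_1\le\gamma_2\le\cdots$. The $\gamma_l$ are the degrees of the homogeneous harmonic sections of $L_U$ with locally finite energy. If $U$ has degree $\gamma$, we set
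\[
\ind U=\#\{l:\gamma_l<\gamma\}.
\]

\begin{theorem}\label{t:index}
There is a residual set $\mathcal G\subset\mathcal D$ such that, for $\Phi\in\mathcal G$, the blow-up $U$ of any critical partition of $\Omega_\Phi$ at any interior zero satisfies $\ind U\le3$.
\end{theorem}

The bound is attained by the regular tetrahedral cone, see \cite[Proposition 2.7]{DSS}.

\subsection{Organization of the paper and main ideas}
Suppose that two solutions vanish to the same order at the same point. Then their difference cannot be dominated by a mode with $\gamma_l<\gamma$. If $\ind U\geq4$, the singularity thus imposes four conditions on the domain, while moving the singular point provides only three parameters. This count is carried out in \S\ref{s:sep} and \S\ref{s:dom}, using the comparison lemmas of \S\ref{s:comp}.

For this argument, the spectrum of the cone must remain almost constant at all smaller scales, uniformly among nearby solutions. We prove this in \S\ref{s:mono} by means of a \L ojasiewicz inequality, following Simon's idea \cite{Si}. A vertex of the link may split into several poles, so the relevant energy cannot be treated as an analytic function. In \S\ref{s:AB} we show that it is definable in an o-minimal structure, which allows us to use Kurdyka's theorem \cite{K}. In \S\ref{s:end} we describe the cones of index at most three. The known results that we use are stated in the appendix as (R1)--(R5).

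\subsection{Notation}
\begin{itemize}
\item $B_r=B_r(0)\subset\R^3$, and $\|f\|_r^2$ is the mean of $|f|^2$ on $B_r$.
\item $e_1,\dots,e_k$ is the standard basis of $\R^k$, and $d(y,y')=\sum_i|y_i-y_i'|$.
\item $H^1_0(O;L_u)$ is the space of sections $v$ with $\nabla v\in L^2$ and $|v|\in H^1_0(O)$.
\item \emph{Definable} means definable in $\R_{\rm an,exp}$, see (R5).
\end{itemize}

\section{Comparison of two solutions}\label{s:comp}

Consider the symmetric bilinear form $\langle y,y'\rangle=\sum_i\hat y_iy_i'$ on $\R^k$. If $y$ and $y'$ are combinations of $e_i$ and $e_j$, then $\langle y,y'\rangle=(y_i-y_j)(y_i'-y_j')$. Let $V,W$ be $\Sigma$-valued $H^1$ maps, $d=d(V,W)$, and let $\partial$ be a partial derivative. Since the derivative of a Sobolev function vanishes a.e.\ on its zero set, we have a.e.
\begin{equation}\label{e:alg}
\begin{gathered}
\langle V-W,V-W\rangle=d^2,\qquad \langle\partial(V-W),\partial(V-W)\rangle=|\partial d|^2,\\
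|\langle\partial V,V-W\rangle|\le|\partial V|\,d,\qquad \big||\partial V|-|\partial W|\big|\le|\partial d|.
\end{gathered}
\end{equation}
Similarly, let $Y\in H^1$ have nonnegative entries, at most two of which are nonzero at each point. Then $\pi Y:=(\max\{\hat Y_i,0\})_i$ takes values in $\Sigma$ and
\begin{equation}\label{e:pi}
|\pi Y|^2=\langle Y,Y\rangle,\qquad|\partial(\pi Y)|^2=\langle\partial Y,\partial Y\rangle.
\end{equation}
If $u\in\cS_\lambda$, then $-\Delta u_i=\lambda u_i$ in $\{u_i>0\}$. Together with \eqref{e:S}, this gives
\begin{equation}\label{e:VI}
\int\langle\nabla u,\nabla\psi\rangle-\lambda\langle u,\psi\rangle\ge0\qquad\text{for }\psi=\eta(w-u),
\end{equation}
whenever $w\in H^1_{\rm loc}$ is $\Sigma$-valued and $\eta\ge0$ is Lipschitz with compact support.

\begin{lemma}\label{l:sub}
If $u\in\cS_\lambda$ and $u'\in\cS_{\lambda'}$, then $d=d(u,u')$ satisfies $-\Delta d\le\lambda d+|\lambda-\lambda'|\,|u'|$.
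\end{lemma}
\begin{proof}
As $d$ is continuous and nonnegative, it suffices to argue near a point where $d>0$. There, for some $i$, either $u_i>0$ and $d=u_i-\hat u'_i$, or $u_i'>0$ and $d=u_i'-\hat u_i$. In both cases the claim follows from \eqref{e:S}.
\end{proof}

The next lemma is a version of the clean-up lemma of \cite{Sun,CL}.

\begin{lemma}\label{l:clean}
Let $u^n\in\cS_{\lambda_n}(B)$ converge to $u\not\equiv0$ in a ball $B$, with $\lambda_n$ bounded. If $u_i\equiv0$, then $u^n_i\equiv0$ on any given compact set $E\subset B$ for large $n$.
\end{lemma}
\begin{proof}
For $y\in E$ and $\rho\le\rho_0$, with $\rho_0$ small, let $\theta_n(y,\rho)$ be the quotient of the $L^2(B_\rho(y))$ norms of $u_i^n$ and $u^n$. We claim that there is $\theta_0>0$ such that $\theta_n(y,\rho)\le\theta_0$ implies $\theta_n(y,\rho/2)\le\theta_n(y,\rho)/2$.

Otherwise, we rescale a sequence of counterexamples to $B_1$ and normalize it. By the doubling property in (R1), it converges to a nonzero solution whose $i$-th component vanishes. The $i$-th components, normalized separately, are subsolutions and hence bounded in $B_{1/2}$. They eventually vanish at each point where the limit solution is nonzero. So they tend to $0$ in $L^2(B_{1/2})$, a contradiction.

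For large $n$ we have $\theta_n(\cdot,\rho_0)\le\theta_0$ on $E$. Hence $\theta_n(y,2^{-j}\rho_0)\to0$ as $j\to\infty$, which is impossible if $u_i^n(y)>0$.
\end{proof}

Suppose that $u^n\to u\not\equiv0$. By Lemma \ref{l:clean}, near a wall of $u$ only the two adjacent components of $u^n$ are present. Thus $L_{u^n}$ is identified with $L_u$ on compact sets not meeting $\Sing u$. If also $u'^n\to u$, we denote by $[u'^n-u^n]$ the section of $L_u$ which equals $\hat u'^n_i-\hat u^n_i$ on $\{u_i>0\}$. On such compact sets and for large $n$, it is smooth and has modulus $d(u^n,u'^n)$. The following linearization is of the kind used in \cite{OV1,DSS}.

\begin{lemma}\label{l:lin}
Let $u^n\in\cS_{\lambda_n}(O)$ and $u'^n\in\cS_{\lambda'_n}(O)$ converge to $u\not\equiv0$, with $\lambda_n,\lambda_n'\to\lambda$. Assume that $d(u^n,u'^n)/\eps_n$ is bounded in $L^2_{\rm loc}(O)$ and that $(\lambda'_n-\lambda_n)/\eps_n\to\dot\lambda$. Then, along a subsequence, $[u'^n-u^n]/\eps_n$ converges locally uniformly in $O\setminus\Sing u$ to a section $v\in H^1_{\rm loc}(O;L_u)$. Moreover,
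\[
(-\Delta-\lambda)v=\dot\lambda\,\bar u\quad\text{weakly in }O,\qquad d(u^n,u'^n)/\eps_n\to|v|\quad\text{in }L^2_{\rm loc}(O).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{l:sub}, $d(u^n,u'^n)/\eps_n$ is bounded in $H^1_{\rm loc}$. Away from $\Sing u$, the sections solve linear equations, and elliptic estimates apply. The equation extends across $\Sing u$ because this set has zero capacity, by (R2).
\end{proof}

\section{Aharonov-Bohm operators with colliding poles}\label{s:AB}

Fix $\Lambda>0$, set $K=\Lambda+1$, and let $q(v)=\int_{\Sp}(|\nabla v|^2-\Lambda v^2)$.

\begin{lemma}\label{l:caps}
Let $\Gamma_0\subset\Sp$ be a closed null set. There are caps $Q_1,\dots,Q_p$, with disjoint closures contained in $\Sp\setminus\Gamma_0$, such that
\begin{equation}\label{e:coer}
q(f)+K\sum_l\frac1{|Q_l|}\Big(\int_{Q_l}f_l\Big)^2\ge\frac12\|f\|_{H^1(\Sp)}^2
\end{equation}
whenever $f\in H^1(\Sp)$, $f_l\in H^1(Q_l)$ and $|f_l|=|f|$ on $Q_l$.
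\end{lemma}
\begin{proof}
By Vitali's theorem, we can choose caps of radius at most $\rho$ which cover $\Sp$ up to area $\rho$. The Poincar\'e inequality on the caps and the embedding $H^1\subset L^4$ on the rest give
\[
\|f\|_{L^2}^2\le C\sqrt\rho\,\|f\|_{H^1}^2+\sum_l|Q_l|^{-1}\Big(\int_{Q_l} f_l\Big)^2.
\]
It suffices to take $\rho$ small.
\end{proof}

Let $n$ be even. For a configuration $X=(a_1,\dots,a_n)$ of distinct points, let $L_X$ be the flat real line bundle with holonomy $-1$ around each $a_j$. Fix $X_0\in(\Sp\setminus\bigcup\overline{Q_l})^n$, whose points \emph{may coincide}, and join the caps by paths avoiding these points. Let $\mathcal N$ be a small semialgebraic open neighborhood of $X_0$, so that the poles stay at a positive distance from the caps and the paths. Let $\mathcal N^*\subset\mathcal N$ be the set of configurations of distinct points.

Parallel transport along the paths defines unit sections $\sigma_l$ of $L_X$ on $Q_l$, up to a common sign. For $X\in\mathcal N^*$ and $\zeta\in\R^p$, we set
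\begin{equation}\label{e:e}
e(X,\zeta)=\min_{v\in H^1(\Sp;L_X)}\big\{q(v)+K|\xi(v)-\zeta|^2\big\},\qquad \xi_l(v)=|Q_l|^{-1/2}\int_{Q_l}v\,\sigma_l .
\end{equation}
By \eqref{e:coer}, this functional is coercive and strictly convex. Moving the poles by diffeomorphisms which depend analytically on $X$, we see that $e$ is real analytic on $\mathcal N^*\times\R^p$. The next proposition controls $e$ up to the collisions.

\begin{proposition}\label{p:def}
The function $e$ is definable.
\end{proposition}

We first study the thin annuli which separate clusters of poles. A \emph{standard coordinate} is a stereographic coordinate $z$ in which the metric is $4(1+|z|^2)^{-2}|dz|^2$. On $\{\eps r<|z|<r\}$, sections of a flat real line bundle are periodic or antiperiodic functions of $\arg z$. Let $\mathfrak n(f^-,f^+)$ be the minimum of the integral defining $q$ over this annulus, among sections with traces $f^-$ on the inner circle and $f^+$ on the outer one.

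\begin{lemma}\label{l:neck}
There is $r_0>0$ such that, for $r\le r_0$ and small $\eps$, the form $\mathfrak n$ is well defined and $\mathfrak n\ge-\|f^+\|^2_{L^2(0,2\pi)}$. Moreover, $\mathfrak n$ is the value at
\[
\big(r,\ \sqrt\eps,\ \eps\log\eps,\ 1/\log\eps\big)
\]
of an analytic function, defined near $[0,r_0]\times\{0\}\subset\R^4$, with values in the bounded quadratic forms on $H^{1/2}\times H^{1/2}$.
\end{lemma}
\begin{proof}
Integration along rays gives $\int v^2\le\frac{r^2}2\int|\nabla v|^2+r^2\|f^+\|^2$, for the Euclidean metric in $z$. This proves the first assertion if $4\Lambda r_0^2\le1$.

A Fourier mode of frequency $\nu\in\{0,\frac12,1,\dots\}$ solves, in the variable $s=|z|$,
\[
(s\partial_s)^2y-\nu^2y+\rho(s^2)y=0,\qquad\rho(t)=4\Lambda t(1+t)^{-2}.
\]
We give power series $\sum c_jt^j$ the algebra norm $\sum|c_j|R^j$. Then $\eta:=\|\rho\|$ is small for small $R$. We look for two solutions of the form
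\[
s^\nu F(s^2),\qquad s^{-\nu}G(s^2)+\kappa s^\nu F(s^2)\log s .
\]
The coefficients must satisfy
\[
4j(j+\nu)F_j+(\rho F)_j=0,\qquad 4j(j-\nu)G_j+(\rho G)_j+2\kappa\big(t^\nu(\nu F+2tF')\big)_j=0 .
\]
We take $F_0=1$, and we normalize $G$ as follows.
\begin{itemize}
\item If $2\nu$ is odd, $G_0=1$ and $\kappa=0$.
\item If $\nu\ge1$ is an integer, $G_0=1$, $G_\nu=0$, and $\kappa=-(\rho G)_\nu/(2\nu)$.
\item If $\nu=0$, $G_0=0$ and $\kappa=1$.
\end{itemize}
For $j\ne\nu$ we have $|j-\nu|\geq1/2$. Hence the contraction principle solves these equations with bounds which are uniform in $\nu$:
\[
\|F-1\|+\|tF'\|+\|G-G_0\|+\|tG'\|\le C\eta,\qquad \nu|\kappa|R^\nu\le C\eta .
\]
As a basis of solutions we use $y_1=(s/r)^\nu F$ and
\[
y_2=\Big(\frac{\eps r}s\Big)^\nu G+\kappa(\eps rs)^\nu F\log\frac sr\quad(\nu>0),\qquad y_2=\frac{G+F\log(s/r)}{\log\eps}\quad(\nu=0).
\]
Consider the values of $y_1,y_2$, and of $s\partial_sy_1,s\partial_sy_2$, at $s=r$ and $s=\eps r$. We write $\eps^\nu=(\sqrt\eps)^{2\nu}$ and, for integer $\nu\ge1$, $\eps^{2\nu}\log\eps=\eps^{2\nu-1}(\eps\log\eps)$. These values then become holomorphic functions of the four variables in the statement, on a small polydisk which does not depend on $\nu$.

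On this polydisk the matrix of values is close to the identity if $\nu>0$, and to $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ if $\nu=0$. The matrix of derivatives is bounded by $C(1+\nu)$. So the $2\times2$ Dirichlet-to-Neumann matrices are holomorphic and bounded by $C(1+\nu)$. Their direct sum is a bounded holomorphic family of forms on $H^{1/2}\times H^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:def}]
Call a definable set $E\subset\mathcal N^*$ \emph{good} if $e$ is definable on $E\times\R^p$. Finite unions of good sets are good. If $\mathcal N^*$ were not good, some ultrafilter on $\mathcal N^*$ would contain the complements of all good sets. We reach a contradiction by finding a good set in it. All limits below are taken along this ultrafilter.

\textbf{Step 1: clusters.} Group the indices according to the limit of $a_j$. To each group $I$ assign the scale $s_I=1$ and a standard coordinate $z_I$ centered at the limit point.

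Given $(I,z_I,s_I)$, split $I$ into classes according to the limit of $b_j=z_I(a_j)/s_I$. For a class $J$ with at least two elements, called a \emph{cluster}, put
\[
c=z_I(a_{\min J}),\qquad z_J=\frac{z_I-c}{1+\bar cz_I},\qquad s_J=\max_{j\in J}|z_J(a_j)|,
\]
and repeat the construction with $(J,z_J,s_J)$. Here $z_J$ is a standard coordinate and $s_J/s_I\to0$. A cluster splits into at least two classes, so the process ends.

For a small fixed $\tau\le r_0$, the \emph{neck} of $J$ is $\{2s_J<|z_J|<\tau s_I\}$. The ratio of its radii is $\eps_J=2s_J/(\tau s_I)\to0$. Removing the necks from $\Sp$ leaves a root piece, which contains the caps and the paths, and one piece for each cluster.

Let $P(X)$ be the list of all $b_j$, $s_J$, $\sqrt{\eps_J}$, $\eps_J\log\eps_J$ and $1/\log\eps_J$. It is a definable function of $X$ and has a finite limit $P_*$.

\textbf{Step 2: an analytic family of forms.} In the coordinate $y=z_I/s_I$, the hole corresponding to $J$ is
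\[
\big\{|y-b|\le\tau|1+s_I^2\bar by|\big\},\qquad b=b_{\min J},
\]
and the classes with one element are punctures. For $P$ near $P_*$, the holes and punctures of each piece are uniformly separated. Using cut-off functions, we map fixed reference pieces onto these pieces by diffeomorphisms which depend analytically on $P$. We choose them to preserve the parametrization of the boundary circles by $\arg z_J$, and to be the identity on the caps and the paths.

The holonomies do not depend on $P$, so $L_X$ pulls back to a fixed bundle on each reference piece. The pieces are joined along a tree. We can therefore choose the signs of these identifications so that radial transport across each neck is the identity.

Let $\mathcal H$ be the direct sum of the $H^1$ spaces of the reference pieces. Minimizing first over the necks, we obtain
\[
e(X,\zeta)=\min_{v\in\mathcal H}\big\{\mathfrak a_{P(X)}(v)+K|\xi(v)-\zeta|^2\big\}.
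\]
By Lemma \ref{l:neck}, $\mathfrak a_P$ is a bounded form on $\mathcal H$ which is analytic in $P$ near $P_*$.

\textbf{Step 3: reduction to finite dimension.} The lower bound in Lemma \ref{l:neck} passes to the limit, and the trace maps into $L^2$ are compact. Hence $\mathfrak a_{P_*}$ is coercive up to a compact form. So $\mathcal H=\mathcal H_0\oplus\mathcal H_1$, where $\dim\mathcal H_0<\infty$ and $\mathfrak a_P$ is coercive on $\mathcal H_1$ for $P$ near $P_*$.

Minimization over $\mathcal H_1$ leaves a quadratic form on $\mathcal H_0\times\R^p$, whose coefficients are analytic near a small closed box centered at $P_*$. Minimization over $\mathcal H_0$ is a definable operation. Thus the set of $X$ for which $P(X)$ lies in this box is good, and it belongs to the ultrafilter.
\end{proof}

Applying (R5) to $e$ and $-e$, we obtain the following inequality. We call \emph{modulus} a nondecreasing function $\omega:(0,\infty)\to(0,\infty)$ with $\int_0^1dx/\omega(x)<\infty$. Note that $x=o(\omega(x))$ as $x\to0$.

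\begin{corollary}\label{c:KL}
There is a modulus $\omega$ such that $\omega(|e|)\le|\nabla e|$ at all points of $\mathcal N^*\times\{|\zeta|<2\}$ where $|e|$ is small and nonzero.
\end{corollary}

\section{Monotonicity formula and stability of cones}\label{s:mono}

For a map $u$ defined in a ball centered at $0$, set
\[
H(r)=\|u(r\,\cdot)\|^2_{L^2(\Sp)},\qquad N(r)=\frac1{rH(r)}\int_{B_r}|\nabla u|^2,\qquad V(r)=\frac{u(r\,\cdot)|_{\Sp}}{\sqrt{H(r)}} .
\]
Let $s=\log r$. For $u\in\cS_0$, the Pohozaev identity gives Almgren's formulas \cite{GS,CL,TT}
\begin{equation}\label{e:alm}
\partial_s\log H=2N,\qquad\partial_sN=2\|\partial_sV\|^2,\qquad\|\nabla V\|^2=N(N+1)+\|\partial_sV\|^2,
\end{equation}
where the norms are those of $L^2(\Sp)$.

\begin{proposition}\label{p:loj}
Given $\gamma>0$ and $k$, there are $\eps_0>0$ and a modulus $\omega$ such that every nonzero $h\in\cS_0(B_1)\cap H^1(B_1)$ with $0<|N(1)-\gamma|\le\eps_0$ satisfies
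\[
\omega\big(|N(1)-\gamma|\big)\le\big(N(1)-N(1/4)\big)^{1/2}.
\]
In particular, for fixed $k$, the degrees of cones have no positive accumulation point.
\end{proposition}
\begin{proof}
Normalize $H(1)=1$, and put
\[
\Lambda=\gamma(\gamma+1),\qquad a=N(1)-\gamma,\qquad\delta^2=N(1)-N(1/4).
\]
After truncating $\omega$, we may assume that $\delta$ is small. Write $h=r^\gamma Z(s)$ for $s\in I=[-\log4,0]$. By \eqref{e:alm},
\begin{equation}\label{e:dt}
\tilde\delta:=\|\partial_sZ\|_{L^2(I\times\Sp)}\le C(|a|+\delta).
\end{equation}
By weak compactness, if $|a|+\delta$ is small, then $Z(0)$ is close in $L^2$ to the set of maps $V_0\in H^1(\Sp;\Sigma)$ of unit $L^2$ norm which satisfy \eqref{e:S} on $\Sp$ with $\lambda=\Lambda$. This set is compact in $L^2$. It is thus enough to argue when $Z(0)$ is close to a fixed $V_0$.

\textbf{Step 1: a penalized problem.} Apply Lemma \ref{l:caps} to the zero set of $V_0$, and let $i(l)$ be the component of $V_0$ which is positive on $\overline{Q_l}$. For $\R^k$-valued maps on $\Sp$, we define
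\[
q(Y,Y')=\int\langle\nabla Y,\nabla Y'\rangle-\Lambda\langle Y,Y'\rangle,\qquad q(Y)=q(Y,Y),\qquad\xi_l(Y)=|Q_l|^{-1/2}\int_{Q_l}\hat Y_{i(l)} .
\]
Call $W\in H^1(\Sp;\Sigma)$ \emph{adapted} if $W_{i(l)}>0$ on each $Q_l$. In this case $|\hat Y_{i(l)}-\hat W_{i(l)}|=d(Y,W)$ on $Q_l$, for every $Y\in H^1(\Sp;\Sigma)$. So \eqref{e:alg} and \eqref{e:coer} give
\begin{equation}\label{e:conv}
q(Y-W)+K|\xi(Y-W)|^2\ge\tfrac12\|d(Y,W)\|_{H^1}^2,\qquad|\xi(Y-W)|\le\|d(Y,W)\|_{L^2}.
\end{equation}

Let $\zeta=\xi(Z(0))$, $\zeta_0=\xi(V_0)$, and $J(Y)=q(Y)+K|\xi(Y)-\zeta|^2$. Since $q(V_0)=0$ and $q(V_0,Y)\ge0$, \eqref{e:conv} implies
\[
J(Y)\ge\tfrac12\|d(Y,V_0)\|_{H^1}^2-2K|\zeta-\zeta_0|\,\|d(Y,V_0)\|_{L^2},\qquad J(V_0)=K|\zeta-\zeta_0|^2 .
\]
Hence $J$ has a minimizer $W$ in $H^1(\Sp;\Sigma)$, with $\|d(W,V_0)\|_{H^1}\le C|\zeta-\zeta_0|$ and $|J(W)|\le C|\zeta-\zeta_0|^2$.

Comparing $W$ with $\pi(W+t\psi e_i)$, for $\psi\ge0$, and using \eqref{e:pi}, we find
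\[
(-\Delta-\Lambda)\hat W_i\ge-C|\zeta-\zeta_0|.
\]
We apply the local maximum principle to $V_{0,i}-\hat W_i$ in $\{V_{0,i}>0\}$. It shows that, if $\zeta$ is close to $\zeta_0$, then $W_{i(l)}>0$ on a fixed neighborhood of $\overline{Q_l}$. In particular, $W$ is adapted. Consequently $J(\pi((1-t)W+tY))=J((1-t)W+tY)$ for $t\in[0,1]$, and differentiation at $t=0$ yields
\begin{equation}\label{e:EL}
q(W,Y-W)+K(\xi(W)-\zeta)\cdot\xi(Y-W)\ge0\qquad\text{for }Y\in H^1(\Sp;\Sigma).
\end{equation}

\textbf{Step 2: passage to Aharonov-Bohm operators.} Outside the closed caps, $W$ locally minimizes $q$ and hence satisfies \eqref{e:S} \cite{CTV}. By (R4), its zero set is a finite graph. Each complementary region either contains a cap, or has first eigenvalue $\Lambda$ and hence area at least $c(\Lambda)$. The number of regions is therefore bounded and, by Euler's formula, so is the number of vertices.

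Let $X$ be the configuration of the odd vertices. These stay at a fixed distance from the caps, so $X$ belongs to one of finitely many sets $\mathcal N^*$ as in \S\ref{s:AB}. The function $|W|$ defines a section of $L_X$. After changing the signs of some entries of $\zeta$, we obtain a vector $\zeta'$ for which this section solves the Euler-Lagrange equation of \eqref{e:e}. By strict convexity,
\[
e(X,\zeta')=J(W),\qquad|\nabla_\zeta e(X,\zeta')|=2K|\xi(W)-\zeta| .
\]
Move one pole by the flow $\Theta_t$ of a smooth vector field supported near it. Since $W$ minimizes $J$,
\[
e(X_t,\zeta')\le J(W\circ\Theta_t^{-1})=e(X,\zeta')+O(t^2).
\]
Hence $\nabla_Xe(X,\zeta')=0$. Corollary \ref{c:KL} now provides a modulus $\omega_0$, independent of $h$, such that
\begin{equation}\label{e:KLW}
\omega_0(|J(W)|)\le2K|\xi(W)-\zeta|\qquad\text{if }J(W)\ne0 .
\end{equation}

\textbf{Step 3: comparison of $Z$ and $W$.} Fix $\chi\in C_c^\infty(-\log4,0)$ with $\int\chi^2=1$, and put
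\[
M^2=\int\chi^2\|d(Z,W)\|_{H^1}^2\,ds.
\]
We use \eqref{e:VI} for $h$, with $\psi=r^{-\gamma-1}\chi^2(W-Z)$. After an integration by parts in $s$, and by \eqref{e:alg}, it becomes
\[
\int\chi^2q(Z,Z-W)\,ds\le\iint\big(2\chi\chi'-(2\gamma+1)\chi^2\big)\langle\partial_sZ,W-Z\rangle-\chi^2|\partial_sZ|^2\le C\tilde\delta M .
\]
On the other hand, \eqref{e:conv} and \eqref{e:EL} give
\[
\tfrac12\|d(Z,W)\|_{H^1}^2\le q(Z,Z-W)+K(\xi(Z)-\zeta)\cdot\xi(Z-W).
\]
Since $|\xi(Z(s))-\zeta|\le C\tilde\delta$ on $I$, we conclude that $M\le C\tilde\delta$. Hence
\begin{equation}\label{e:xi}
|\xi(W)-\zeta|\le C\tilde\delta .
\end{equation}
Moreover, $q(Z)-q(W)\le2q(Z,Z-W)+\Lambda\|d(Z,W)\|^2_{L^2}$ and $q(W)\le J(W)\le J(Z)$. Therefore
\[
\Big|\int\chi^2q(Z)\,ds-J(W)\Big|\le C\tilde\delta^2 .
\]
By \eqref{e:alm}, $q(Z)=\|Z\|^2\big((N-\gamma)(N+\gamma+1)+\|\partial_sV\|^2\big)$, and $N-\gamma=a+O(\delta^2)$ on $I$. Using \eqref{e:dt} and absorbing the term $a^2$, we get
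\[
|a|\le C_1\max\{|J(W)|,\delta^2\}.
\]
If the maximum is $\delta^2$, then $\sqrt{|a|/C_1}\le\delta$. Otherwise \eqref{e:KLW}, \eqref{e:xi} and \eqref{e:dt} give $\omega_0(|a|/C_1)\le C(|a|+\delta)$, and the term $|a|$ is absorbed by the left-hand side. The inequality follows with $\omega(x)=c\min\{\sqrt x,\omega_0(x/C_1)\}$. The last assertion follows because $\delta=0$ for a cone.
\end{proof}

\begin{proposition}\label{p:stab}
Let $U$ be a cone of degree $\gamma$ and let $\eps>0$. There is $\delta>0$ with the following property. Suppose that
\begin{equation}\label{e:close}
u\in\cS_\lambda(B_2),\qquad\lambda\le\delta,\qquad\|u-U\|_{L^2(B_2)}\le\delta,\qquad\gamma(u,0)\ge\gamma .
\end{equation}
Then $\|u(r\,\cdot)/\sqrt{H(r)}-U\|_1\le\eps$ for all $r\le1$, and $V(r)$ converges as $r\to0$.
\end{proposition}
\begin{proof}
By (R1), $N(1)$ is close to $\gamma$ and $V(1)$ is close to $U$. Let $r_j=4^{-j}$, and suppose that $N(r_j)\le\gamma+1$. Let $h\in\cS_0(B_1)$ minimize the Dirichlet energy among $\Sigma$-valued maps with trace $V(r_j)$.

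By Lemma \ref{l:sub}, the distance between $h$ and $u(r_j\,\cdot)/\sqrt{H(r_j)}$ has $H^1_0(B_1)$ norm at most $C\lambda r_j^2$. By \eqref{e:alg}, for $\vartheta\in[1/4,1]$, the quantities $N(\vartheta r_j)$, $V(\vartheta r_j)$ and $H(\vartheta r_j)/H(r_j)$ differ from the corresponding quantities of $h$ at radius $\vartheta$ by $O(\lambda r_j^2)$. With a large constant $A$, put
\[
a_j=N(r_j)-\gamma+A\lambda r_j^2,\qquad b_j^2=N_h(1)-N_h(1/4)+\lambda r_j^2 .
\]
Then \eqref{e:alm} gives
\[
a_j-a_{j+1}\ge b_j^2,\qquad\|V(r)-V(r_j)\|\le Cb_j\quad\text{for }r\in[r_{j+1},r_j].
\]
By induction, these estimates hold for all $j$. The sequence $a_j$ decreases to $\gamma(u,0)-\gamma\ge0$.

Either $|N_h(1)-\gamma|\geq a_j/2$, in which case Proposition \ref{p:loj} applies, or $a_j\le Cb_j^2$. So there is a modulus $\omega_1$ with $\omega_1(a_j)\le b_j$ whenever $a_j>0$. It follows that
\[
\sum_jb_j\le\sum_{a_j>0}\frac{a_j-a_{j+1}}{\omega_1(a_j)}\le\int_0^{a_0}\frac{dx}{\omega_1(x)},
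\]
and the right-hand side tends to $0$ with $\delta$. Thus $V(r)$ converges and stays close to $U$. Since $H(\vartheta r_j)/H(r_j)$ stays close to $\vartheta^{2\gamma}$, the estimate in $B_1$ follows.
\end{proof}

At any zero of a nonzero solution, we may take for $U$ a subsequential limit of the rescalings. Proposition \ref{p:stab} then shows that the blow-up exists.

\section{Solutions with the same singular point}\label{s:sep}

\begin{proposition}\label{p:sep}
Let $U$ be a cone of degree $\gamma$, and let $\beta\in(0,\gamma)$ be different from all $\gamma_l$. There are $\delta,C>0$ with the following property. If $(u,\lambda)$ and $(u',\lambda')$ satisfy \eqref{e:close}, and $d=d(u,u')$ satisfies $\|d\|_{1/2}\ge2^{-\beta}\|d\|_1$, then
\[
\|d\|_1\le C|\lambda-\lambda'| .
\]
\end{proposition}
\begin{proof}
We first prove a three-ball inequality. Write $m(r)=\|u\|_r+\|u'\|_r$. We claim that there is $\delta_1>0$ for which the following holds. Suppose that $\lambda,\lambda'\le\delta_1$, that each of $u,u'$ has a positive multiple within $\delta_1$ of $U$ in $L^2(B_1)$, and that
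\begin{equation}\label{e:three}
|\lambda-\lambda'|\,m(1)\le\delta_1\|d\|_1,\qquad\|d\|_{1/2}\ge2^{-\beta}\|d\|_1>0 .
\end{equation}
Then $\|d\|_{1/4}\ge2^{-\beta}\|d\|_{1/2}$.

If not, take a sequence of counterexamples with $\delta_1\to0$ and $m(1)=1$. Along a subsequence, $u\to cU$ and $u'\to c'U$. If $c\ne c'$, then $\|d\|_{1/2}/\|d\|_1\to2^{-\gamma}$, contrary to \eqref{e:three}. If $c=c'$, Lemma \ref{l:lin} with $\eps_n=\|d\|_1$ gives a harmonic section $v$ of $L_U$ such that
\[
\|v\|_1\le1,\qquad\|v\|_{1/2}\ge2^{-\beta},\qquad\|v\|_{1/4}\le2^{-\beta}\|v\|_{1/2}.
\]
Expansion in eigenfunctions gives $\|v\|_r^2=\sum_l\alpha_l^2r^{2\gamma_l}$. By the Cauchy-Schwarz inequality, $\|v\|^2_{1/2}\le\|v\|_1\|v\|_{1/4}$, with equality only if $v$ is homogeneous. The three inequalities above force equality, with degree $\beta$. This is excluded, and the claim is proved.

Fix $\beta'\in(\beta,\gamma)$. By Proposition \ref{p:stab}, if $\delta$ is small, then the closeness assumption of the claim holds at every scale $r\le1$, and $m(r/2)\le2^{-\beta'}m(r)$. Suppose that \eqref{e:three} holds. Rescaling by $r$ replaces $\lambda$ with $r^2\lambda$, and $m$ decays faster than $r^\beta$. By induction, \eqref{e:three} then holds at every scale $2^{-j}$. Therefore
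\[
2^{-j\beta}\|d\|_1\le\|d\|_{2^{-j}}\le C2^{-j\beta'}\qquad\text{for all }j,
\]
which is impossible. So either $d=0$ or the first condition in \eqref{e:three} fails.
\end{proof}

\begin{lemma}\label{l:modes}
Let $u\in\cS_\lambda$ have blow-up $U$ at $0$, of degree $\gamma$, and let $\gamma_4<\beta<\gamma$. For all small $r$, there is a four-dimensional space of solutions $v\in H^1(B_{2r};L_u)$ of $-\Delta v=\lambda v$ whose nonzero elements satisfy
\begin{equation}\label{e:low}
\|v\|_{r/2}>2^{-\beta}\|v\|_r .
\end{equation}
\end{lemma}
\begin{proof}
Let $\phi_1,\dots,\phi_4$ be homogeneous harmonic sections of $L_U$, orthonormal on $\Sp$, of degrees $\gamma_1,\dots,\gamma_4$. The nonzero elements of their span satisfy \eqref{e:low} with $r=1$. This property is stable under small perturbations of the $\phi_j$ in $L^2(B_1)$.

Since $\Sing U$ has zero capacity, there are smooth sections $\psi_j$, vanishing near $\Sing U$, which are arbitrarily close to $\phi_j$ in $H^1(B_2)$. For small $r$ they are also sections of $L_{u(r\,\cdot)}$. Let $v_j^r$ solve $-\Delta v_j^r=r^2\lambda v_j^r$, with $v_j^r-\psi_j\in H_0^1(B_2;L_{u(r\,\cdot)})$.

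These sections are bounded in $H^1$, so their moduli are bounded in $L^6$. As $r\to0$, they converge away from $\Sing U$, without loss of $L^2$ mass, to the harmonic section of $L_U$ with the boundary values of $\psi_j$. By the Dirichlet principle, this limit is within $C\|\psi_j-\phi_j\|_{H^1}$ of $\phi_j$. It remains to scale back.
\end{proof}

\section{Perturbation of the domain}\label{s:dom}

Throughout this section, $u^0$ is a critical partition of $\Omega=\Omega_{\Phi_0}$ with eigenvalue $\lambda_0$. We write $L=L_{u^0}$. Triples $(\Phi,\lambda,u)$ are compared in the topology of $\mathcal D\times\R\times L^2(\R^3)$.

\begin{lemma}\label{l:patch}
After relabeling the components, there is a ball $B_*$ centered on $\partial\Omega$ with the following property. Every critical partition $u$ of $\Omega_\Phi$, with $(\Phi,\lambda,u)$ close to $(\Phi_0,\lambda_0,u^0)$, satisfies $u_1>0$ in $\Omega_\Phi\cap2B_*$.
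\end{lemma}
\begin{proof}
The components $u_i$, extended by zero, are subsolutions in $\R^3$. In particular, they are uniformly bounded. Let $\mu_i=(-\Delta-\lambda)\hat u_i\ge0$. For $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$, let $h\in H^1_0(\Omega_\Phi)$ solve
\[
-\Delta h=\lambda\hat u_i+\chi\mu_i .
\]
Then $h\le\hat u_i$. Near the boundary, $h$ is of class $C^1$ and depends continuously on $(\Phi,\lambda,u)$ in this norm. It therefore suffices to find $i$ and $\chi$ such that, for $u=u^0$, the outer derivative $\partial_\nu h$ is negative at some point.

If there were none, each $h$, extended by zero, would satisfy $-\Delta h\ge\lambda_0\hat u^0_i$ in $\R^3$. As $\chi$ increases to $1$, $h$ increases to $\hat u_i^0$. We would get $u^0\in\cS_{\lambda_0}(\R^3)$. Since $u^0$ vanishes outside $\Omega$, this contradicts the finiteness of the order in (R1).
\end{proof}

Let $\Gamma=\partial\Omega\cap B_*$. Near $\Gamma$ the bundle $L$ is trivial, and $\partial_\nu u_1^0<0$ on $\Gamma$. The space $H^1_0(\Omega;L)$ embeds compactly into $L^2$. So the kernel $\mathcal K$ of $-\Delta-\lambda_0$ in this space has finite dimension, and it contains $\bar u^0$.

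The set $\Omega\setminus\Sing u^0$ is connected, by (R2), and solutions are analytic in it. Hence the map $w\mapsto\partial_\nu w|_\Gamma$ is injective on $\mathcal K$. We say that a section has \emph{boundary value} $g\in C_c^\infty(\Gamma)$ if it differs by an element of $H^1_0(\Omega;L)$ from a smooth extension of $g$ supported in $B_*$.

The next lemma is the classical Runge approximation argument.

\begin{lemma}\label{l:runge}
Let $B$ be a ball with $\overline{2B}\subset\Omega\setminus\overline{B_*}$. Every solution $v_0\in H^1(2B;L)$ of $-\Delta v_0=\lambda_0v_0$ is a limit in $L^2(B)$ of solutions in $\Omega$ with boundary values in $C_c^\infty(\Gamma)$.
\end{lemma}
\begin{proof}
Let $f\in L^2(B;L)$ be orthogonal to all these solutions. In particular $f\perp\mathcal K$, so there is $w\in H^1_0(\Omega;L)$ with $(-\Delta-\lambda_0)w=f$.

By the Fredholm alternative, $g$ is the boundary value of a solution exactly when it is orthogonal on $\Gamma$ to $\partial_\nu\mathcal K$. For every such $g$, Green's formula gives $\int_\Gamma g\,\partial_\nu w=0$. After subtracting an element of $\mathcal K$ from $w$, we may thus assume that $\partial_\nu w=0$ on $\Gamma$. By unique continuation, $w$ vanishes on the connected set $\Omega\setminus(\overline B\cup\Sing u^0)$. Testing the equation of $v_0$ with $w$, we get $\int fv_0=0$.
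\end{proof}

\begin{proposition}\label{p:nowhere}
Suppose that the blow-up $U$ of $u^0$ at $x_0\in\Omega$ has degree $\gamma$ and $\ind U\ge4$. Consider the quadruples $(\Phi,\lambda,u,x)$ such that $u$ is a critical partition of $\Omega_\Phi$ with eigenvalue $\lambda$ and $\gamma(u,x)\ge\gamma$. Those which lie in a small neighborhood of $(\Phi_0,\lambda_0,u^0,x_0)$ project onto a nowhere dense subset of $\mathcal D$.
\end{proposition}
\begin{proof}
We may assume that $x_0=0$. Choose $\beta\in(\gamma_4,\gamma)$ different from all $\gamma_l$, and let $\delta$ be given by Proposition \ref{p:sep}. Fix $r$ so small that Lemma \ref{l:modes} applies and that the normalized rescaling of $u^0$ by $r$ satisfies \eqref{e:close} with $\delta/2$. We also require that $\|u^0\|_{r/2}<2^{-\beta}\|u^0\|_r$.

\textbf{Step 1: the linearized problem.} By Lemmas \ref{l:modes} and \ref{l:runge}, there are solutions $v_1,\dots,v_4$ in $\Omega$, with boundary values $g_1,\dots,g_4\in C_c^\infty(\Gamma)$, such that every nontrivial combination of them satisfies \eqref{e:low}. We add functions $g_5,\dots,g_M\in C_c^\infty(\Gamma)$ so that the map
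\[
w\mapsto\Big(\int_\Gamma g_j\,\partial_\nu w\Big)_{j\le M}
\]
is injective on $\mathcal K$. We choose vector fields $Y_j\in C_c^\infty(B_*;\R^3)$ with $-Y_j\cdot\nabla u_1^0=g_j$ on $\Gamma$. For $t\in\R^M$, put $Y_t=\sum t_jY_j$ and $\Phi^t=({\rm id}+Y_t)\circ\Phi$.

Fix a closed ball $B_0\subset\{u_1^0>0\}$, disjoint from $\overline{B_*}$. By the choice of $r$ and unique continuation, the sections $\bar u^0,v_1,\dots,v_4$ are linearly independent on $B_0$. So there is a functional $\ell(v)=\int_{B_0}\varphi v$ with $\ell(\bar u^0)=1$ and $\ell(v_j)=0$ for $j\le4$. We normalize nearby partitions by $\ell(u_1)=1$.

Let $\mathcal T$ be the space of triples $(\tau,\dot\lambda,v)$, with $\tau\in\R^M$, such that
\begin{equation}\label{e:T}
(-\Delta-\lambda_0)v=\dot\lambda\,\bar u^0,\qquad v\text{ has boundary value }\sum_j\tau_jg_j,\qquad\ell(v)=0 .
\end{equation}
Solvability of the boundary value problem imposes $\dim\mathcal K$ independent conditions on $(\tau,\dot\lambda)$. Its solution is unique modulo $\mathcal K$, and $\ell$ is nonzero on $\mathcal K$. Hence $\dim\mathcal T=M$.

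Let $\mathcal W\subset\mathcal T$ be the four-dimensional subspace spanned by the triples $(\tau^j,0,v_j)$, $j\le4$, where $\tau^j$ is the $j$-th coordinate vector. The coordinate functions, together with integrals of $v$ against test functions in $B_0$, separate the points of $\mathcal T\times\R^3$. Taking combinations of these functionals, we obtain a linear map $\Pi$ with values in $\R^{M-1}$ such that
\begin{equation}\label{e:ker}
\ker\Pi|_{\mathcal T\times\R^3}=\mathcal W\times\{0\}.
\end{equation}
We also apply $\Pi$ to quadruples $z=(t,\lambda,u,x)$, with $u_1$ in place of $v$.

\textbf{Step 2: a Lipschitz estimate.} Call $z$ \emph{singular over $\Phi$} if $u$ is a critical partition of $\Omega_{\Phi^t}$ with eigenvalue $\lambda$, $\ell(u_1)=1$, and $\gamma(u,x)\ge\gamma$. We claim that
\begin{equation}\label{e:lip}
|t-t'|\le C|\Pi(z')-\Pi(z)|
\end{equation}
whenever $\Phi$ is close to $\Phi_0$, and $z,z'$ are singular over $\Phi$ and close to $z_0=(0,\lambda_0,u^0,0)$.

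Suppose not, and take a sequence of counterexamples with $\Phi\to\Phi_0$ and $z,z'\to z_0$. We omit the index of the sequence. The map $\Psi=({\rm id}+Y_{t'})\circ({\rm id}+Y_t)^{-1}$ sends $\Omega_{\Phi^t}$ onto $\Omega_{\Phi^{t'}}$ and is the identity outside $B_*$. Put
\[
\tilde d=d(u,u'\circ\Psi),\qquad\eps=|t-t'|+|\lambda-\lambda'|+\|\tilde d\|_{L^2}+|x-x'|>0 .
\]
Then $\Pi(z')-\Pi(z)=o(\eps)$.

By Lemma \ref{l:patch}, near $B_*$ both $u$ and $u'$ have a single nonzero component, which is uniformly smooth up to the boundary. Combining this with Lemma \ref{l:sub}, we get $-\Delta\tilde d\le\lambda\tilde d+C\eps$ in $\Omega_{\Phi^t}$. So $\tilde d/\eps$ is bounded in $H^1_0(\Omega_{\Phi^t})$ and is precompact in $L^2(\R^3)$. By Lemma \ref{l:lin}, along a subsequence,
\[
\frac1\eps\big(t'-t,\ \lambda'-\lambda,\ [u'-u],\ x'-x\big)\to(\tau,\dot\lambda,v,\dot x).
\]
Furthermore, $\tilde d/\eps\to|w|$ in $L^2$, where $w=v+Y_\tau\cdot\nabla\bar u^0$ belongs to $H^1_0(\Omega;L)$. Thus \eqref{e:T} holds, and
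\[
|\tau|+|\dot\lambda|+\|w\|_{L^2}+|\dot x|=1 .
\]
The limit is therefore a nonzero element of $\mathcal T\times\R^3$ in the kernel of $\Pi$. By \eqref{e:ker}, we have $\dot x=0$ and $\dot\lambda=0$, and $v$ is a nontrivial combination of $v_1,\dots,v_4$.

Now let $d=d\big(u(x+\cdot),u'(x'+\cdot)\big)$. The solutions are uniformly Lipschitz near $0$, and $|x-x'|=o(\eps)$. Hence $d/\eps\to|v|$ in $L^2(B_r)$. By \eqref{e:low}, eventually
\[
\|d\|_{r/2}\ge2^{-\beta}\|d\|_r,\qquad\|d\|_r\ge c\,\eps,\qquad|\lambda-\lambda'|=o(\eps).
\]
After rescaling by $r$ and dividing by the normalization constant of $u^0$, both translated solutions satisfy \eqref{e:close}. This contradicts Proposition \ref{p:sep} and proves \eqref{e:lip}.

\textbf{Step 3: conclusion.} Let $\mathcal A\subset\mathcal D$ be the projection of the normalized quadruples in a small closed neighborhood of $(\Phi_0,\lambda_0,u^0,0)$. By the $H^1_0$ bound on eigenfunctions and the upper semicontinuity of the order, $\mathcal A$ is closed.

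Let $\Phi\in\mathcal A$. By \eqref{e:lip}, the set of small $t\in\R^M$ with $\Phi^t\in\mathcal A$ is a Lipschitz image of a subset of $\R^{M-1}$. It is therefore a null set, and $\Phi$ is not an interior point of $\mathcal A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:index}]
By Proposition \ref{p:loj}, there are only countably many pairs $(k,\gamma)$ for which a cone of degree $\gamma$ exists. Fix such a pair. Consider all quadruples $(\Phi,\lambda,u,x)$ for which the blow-up of $u$ at $x$ has degree $\gamma$ and index at least four. They form a separable metric space. By Proposition \ref{p:nowhere}, this space is covered by open sets with nowhere dense projection in $\mathcal D$. Passing to a countable subcover, we see that its projection is meager. We let $\mathcal G$ be the complement of the union of these projections.
\end{proof}

\section{Cones of index at most three}\label{s:end}

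\begin{proposition}\label{p:class}
A cone with $\ind U\le3$ is of type I, Y or T.
\end{proposition}
\begin{proof}
Suppose first that $U$ is invariant in the direction $x_3$. Then it consists of $m\ge2$ equal sectors, and $\gamma=m/2$. If $m\geq4$ is even, $L_U$ is trivial and $1,x_1,x_2,x_3$ are harmonic sections of degree less than $\gamma$. If $m\ge5$ is odd, the same holds for the real and imaginary parts of $(x_1+ix_2)^{1/2}$ and $(x_1+ix_2)^{3/2}$. Hence $m\in\{2,3\}$, and $U$ is of type I or Y.

Suppose now that $U$ has no invariant direction. The three partial derivatives of $\bar U$ are linearly independent harmonic sections of degree $\gamma-1$. They are bounded on $\Sp$, by (R1), and hence they are eigenfunctions there. It follows that
\[
\gamma_1=\gamma_2=\gamma_3=\gamma-1,\qquad\gamma_4=\gamma .
\]

The number $b$ of poles is even. It is not zero, because the first eigenvalue of the Laplacian is simple. To exclude $b=2$ we use an argument from \cite{HHOO}. The term of order $1/2$ in the expansion at a pole has two real coefficients. So some nonzero ground state vanishes to order at least $3/2$ at the first pole. By (R4), its nodal graph has a vertex of degree at least three and at most one vertex of degree one. The graph therefore contains a cycle. The restriction of the ground state to one side of this cycle is again a ground state, contrary to unique continuation. Thus $b\ge4$.

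Next, the link has at most four complementary regions. Indeed, suppose that there are five. The restrictions of $\bar U$ to four of them span a space on which the Rayleigh quotient equals $\gamma(\gamma+1)$. This space contains a nonzero element orthogonal to the three ground states. Such an element is an eigenfunction, and it vanishes on the fifth region, which is impossible.

Let $F\le4$ be the number of regions and $c\geq1$ the number of components of the link. Euler's formula gives
\[
4\le b\le\sum_{\text{vertices}}(\deg-2)=2(F-1-c)\le4 .
\]
So $F=4$, $c=1$, and there are exactly four vertices, all of degree three. Hence $U$ is of type T.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\mathcal G$ be as in Theorem \ref{t:index}. Blow-ups exist by Proposition \ref{p:stab}, and they are of type I, Y or T by Proposition \ref{p:class}. Statements (i) and (ii) follow from (R2) and (R3). Statement (iv) follows by applying Lemma \ref{l:clean} to the rescalings of $u$, since each blow-up has at most four nonzero components.

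To prove (iii), we first observe that a cone of type T has degree larger than $3/2$. Indeed, its order at a vertex of the link is $3/2$. If its degree were not larger, Almgren's formula centered at that vertex would make the cone invariant along the corresponding ray. By Proposition \ref{p:loj}, there is then $c_k>0$ such that every cone of type T has degree at least $3/2+c_k$.

Suppose that points $x_n\ne x$ of type T converge to $x\in\Omega_\Phi$. Rescale at $x$ by $|x_n-x|$. Along a subsequence, the rescaled points converge to some $y\in\Sp$. If $U$ is the blow-up at $x$, upper semicontinuity gives $\gamma(U,y)\ge3/2+c_k$. But a cone of type I, Y or T has order at most $3/2$ at every point of $\Sp$. This contradiction completes the proof.
\end{proof}

\section*{Appendix: known results}

Let $0\not\equiv u\in\cS_\lambda(O)$, with $O\subset\R^3$ connected. The map $u(x)e^{\sqrt\lambda\,x_4}$ belongs to $\cS_0(O\times\R)$, and hence it locally minimizes the Dirichlet energy among $\Sigma$-valued maps (see \cite[\S2]{OV1}). Conversely, minimizers belong to $\cS_0$ \cite{CTV}. Statements (R1)--(R3) are the known results on minimizers, applied to this map.

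\begin{enumerate}[\rm (R1)]
\item \cite{GS,CTV,CL,TT} The local Lipschitz constant of $u$ is controlled by $\lambda$ and the $L^2$ norm. Convergence of solutions in $L^2_{\rm loc}$, with convergent eigenvalues, is locally uniform, is strong in $H^1_{\rm loc}$, and preserves \eqref{e:S}. The order is finite and is upper semicontinuous in $(\lambda,u,x)$. Along a sequence with nonzero limit, the doubling inequality $\int_{B_{2\rho}(y)}|u|^2\le C\int_{B_\rho(y)}|u|^2$ holds uniformly for $y$ in a compact set and small $\rho$. At a zero $x$, every sequence of normalized rescalings has a subsequence converging to a cone of degree $\gamma(u,x)$.

\item \cite{GS,CL,TT,Al} Every zero has order at least one. Near a zero of order one, exactly two components $u_i,u_j$ are nonzero, and $u_i-u_j$ solves $-\Delta f=\lambda f$ with nonvanishing gradient. The set $\Sing u$ is relatively closed and has locally finite one-dimensional Hausdorff measure. In particular, it has zero capacity and does not disconnect any domain.

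\item \cite[Theorem 1.1]{OV1} Near a zero of order $3/2$, the zero set consists of three $C^{1,\alpha}$ surfaces which meet at $120^\circ$ along a common $C^{1,\alpha}$ curve.

\item \cite{CTV,TT} A nonzero solution $V$ of \eqref{e:S} in a connected open subset of $\Sp$ is locally Lipschitz. Its zero set is a locally finite graph, whose edges meet with equal angles at vertices of degree at least three. Each edge separates two distinct components $V_i,V_j$, and $V_i-V_j$ solves the eigenvalue equation across it. Similarly \cite{HHOO}, the zero set of a real eigenfunction of $L_X$ is a finite graph. Its degree at a point is twice the vanishing order, and is odd exactly at the poles.

\item The structure $\R_{\rm an,exp}$, generated by the semialgebraic sets, the exponential, and the restrictions of analytic functions to compact boxes, is o-minimal \cite{DM}. Kurdyka's theorem \cite[Theorem 1]{K} states the following. If $f>0$ is differentiable and definable on a bounded open set, then there are $c>0$ and a positive, increasing, definable $C^1$ function $\psi$ such that $\psi'(f)|\nabla f|\ge c$ wherever $f$ is small. Since $\psi'$ is monotone near $0$, this gives $\omega(f)\le|\nabla f|$ for some modulus $\omega$.
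\end{enumerate}

\end{document}
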